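\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\vec{1}}
\newcommand{\rmax}{\operatorname{m}}

\begin{document}

\title[Numerical criteria]{Numerical criteria for fully non-linear elliptic equations on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Existence theorems for fully non-linear elliptic equations on complex manifolds assume that a subsolution is given. For a class of polynomial equations of arbitrary degree, we show that this assumption is equivalent to the positivity of explicit intersection numbers. In particular we prove Sz\'ekelyhidi's conjecture on complex Hessian quotient equations, and a Demailly--P\u{a}un theorem for $k$-positive classes, on every closed K\"ahler manifold. Neither projectivity nor a uniform lower bound is assumed. In the limiting case, the obstructing subvarieties form an analytic set. We also characterize the solvability of the Dirichlet problem for the complex $k$-Hessian equation on strictly pseudoconvex domains in K\"ahler manifolds.
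\end{abstract}

\maketitle

\section{Introduction}

Two theorems together decide when the complex Monge--Amp\`ere equation is solvable on a closed K\"ahler manifold. By Yau \cite{Yau}, it suffices that the given class contain a K\"ahler form. By Demailly--P\u{a}un \cite{DP}, this can be read off from integrals over subvarieties.

The first theorem has been extended to general equations of Caffarelli--Nirenberg--Spruck type \cite{CNS}. We refer to Dinew--Ko{\l}odziej \cite{DK} and Sz\'ekelyhidi \cite{Sz} for closed manifolds, and to Collins--Picard \cite{CP} and Yuan \cite{Yu1,Yu3} for the Dirichlet problem. Each of these results starts from an admissible form or a subsolution, that is, from a solution of a non-linear differential inequality. The purpose of this paper is to extend the second theorem, and so to decide when that inequality can be solved.

Let $(M,\omega)$ be a connected K\"ahler manifold of complex dimension $n$, and let $\chi$ be a smooth closed real $(1,1)$-form. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\chi_u=\chi+dd^cu$, and we denote by $\lambda(\chi_u)$ the eigenvalues with respect to $\omega$. Let $S_j=\sigma_j/\binom nj$ be the normalized elementary symmetric functions, and let $\Gamma_k=\{S_1>0,\dots,S_k>0\}$. A form with eigenvalues in $\Gamma_k$ is called \emph{$k$-positive}. A real polynomial
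$$p(t)=\sum_{j=0}^ka_jt^j,\qquad a_k>0,\quad 1\le k\le n,$$
has the \emph{polarization} $P=\sum a_jS_j$. We study the equation $P(\lambda(\chi_u))=\psi$, that is,
\begin{equation}\label{main}
\sum_{j=0}^k a_j\,\chi_u^j\wedge\omega^{n-j}=\psi\,\omega^n .
\end{equation}

Put $\one=(1,\dots,1)$. Let $\D\subset\R^n$ be the connected component of $\{P>0\}$ that contains $t\one$ for large $t$. A form with eigenvalues in $\D$ is called \emph{admissible}. Our structure condition is
\begin{equation}\label{S}
\D \mbox{ is convex and } \log P \mbox{ is concave in } \D .
\end{equation}
When $\psi=0$ we also need the equation to be elliptic:
\begin{equation}\label{N}
\partial_iP>0 \mbox{ on } \partial\D,\quad 1\le i\le n .
\end{equation}
These conditions allow the $k$-Hessian equations, the Hessian quotient equations, and the deformed Hermitian Yang--Mills equation with critical or supercritical phase; see Appendix \ref{app}.

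By a \emph{subvariety} we mean a compact irreducible analytic subset. If $M$ is closed, $M$ itself is included. For a subvariety $V$ of dimension $d>n-k$ we set
\begin{equation}\label{I}
I_\chi(V)=\sum_{j=n-d}^k \frac{j!\,a_j}{(j-n+d)!}\int_V\chi^{j-n+d}\wedge\omega^{n-j}.
\end{equation}
This number depends only on $V$ and the classes $[\chi]$, $[\omega]$.

\subsection{Statement of main results}

Our first theorem is Conjecture 23 of Sz\'ekelyhidi \cite{Sz}.

\begin{theorem}\label{thm-quot}
Let $(M,\omega)$ be a closed K\"ahler manifold, let $1\le l<k\le n$, and let $\chi$ be closed and $k$-positive. Put $c=\int_M\chi^l\wedge\omega^{n-l}/\int_M\chi^k\wedge\omega^{n-k}$. The following are equivalent.
\begin{enumerate}
\item There is a smooth $u$ such that $\chi_u$ is $k$-positive and
$$\chi_u^l\wedge\omega^{n-l}=c\,\chi_u^k\wedge\omega^{n-k}.$$
\item There is a $k$-positive form $\underline\chi\in[\chi]$ with
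$$ck\,\underline\chi^{k-1}\wedge\omega^{n-k}-l\,\underline\chi^{l-1}\wedge\omega^{n-l}>0.$$
\item Every subvariety $V$ of codimension $m$, $1\le m\le l$, satisfies
$$\frac{c\,k!}{(k-m)!}\int_V\chi^{k-m}\wedge\omega^{n-k}>\frac{l!}{(l-m)!}\int_V\chi^{l-m}\wedge\omega^{n-l}.$$
\end{enumerate}
\end{theorem}

The equivalence of (1) and (2) is due to Sz\'ekelyhidi \cite[Corollary 3]{Sz}. The new assertion is that (3) is sufficient. For general $p$ we prove the following.

\begin{theorem}\label{thm-crit}
Let $(M,\omega)$ be a closed K\"ahler manifold and assume \eqref{S}. Consider the inequalities
\begin{equation}\label{num}
I_{\chi+t\omega}(V)>0,\qquad t\ge0,\quad \dim V>n-k .
\end{equation}
\begin{enumerate}
\item[(a)] The class $[\chi]$ contains a smooth admissible form if and only if \eqref{num} holds for all $(t,V)$. In that case \eqref{main} has a smooth admissible solution for every smooth $\psi>0$ with $\int_M\psi\,\omega^n=I_\chi(M)$.
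\item[(b)] Suppose that \eqref{N} holds and $I_\chi(M)=0$. Then \eqref{main} with $\psi=0$ has a smooth solution with $\lambda(\chi_u)\in\partial\D$ if and only if \eqref{num} holds for all $(t,V)\ne(0,M)$.
\end{enumerate}
\end{theorem}

For $p=t^k$, part (a) says that $[\chi]$ contains a $k$-positive form if and only if
\begin{equation}\label{numk}
\int_V(\chi+t\omega)^{k-n+d}\wedge\omega^{n-k}>0\quad\mbox{whenever } t\ge0,\ d=\dim V>n-k .
\end{equation}
A criterion of this kind was conjectured by Murakami \cite{Mu}. For $k=n$ it is the theorem of Demailly--P\u{a}un.

Both theorems follow from a result that is local near a compact analytic set $Z\subset M$. We call $\chi$ \emph{positive along $Z$} if some $\chi_u$, $u\in C^\infty(M)$, is admissible at all points of $Z$. We call it \emph{nef along $Z$} if $\chi+t\omega$ is positive along $Z$ for all $t>0$. A subvariety $V$ is \emph{null} if $\dim V>n-k$ and $I_\chi(V)=0$.

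\begin{theorem}\label{thm-null}
Assume \eqref{S}. Let $Z$ be a compact analytic subset of a K\"ahler manifold $(M,\omega)$, and let $\chi$ be nef along $Z$. Then the union $N$ of all null subvarieties of $Z$ is the union of finitely many of them. Moreover, there are $\delta,\delta'>0$ with the following properties.
\begin{enumerate}
\item[(a)] For every continuous $\gamma:Z\to(-\infty,\delta]$ that is negative on $N$, there is $u\in C^\infty(M)$ such that $\chi_u-\gamma\omega$ is admissible at all points of $Z$.
\item[(b)] Every subvariety $V\subset Z$ with $V\not\subset N$ and $d=\dim V>n-k$ satisfies $I_\chi(V)\ge\delta'\int_V\omega^d$.
\end{enumerate}
In particular, $\chi$ is positive along $Z$ if $N=\emptyset$.
\end{theorem}

Since $M$ need not be closed here, we can also construct subsolutions for the Dirichlet problem
\begin{equation}\label{dir}
\chi_u^k\wedge\omega^{n-k}=\psi\,\omega^n,\quad \lambda(\chi_u)\in\Gamma_k\ \mbox{ in }\bar M,\qquad u=\varphi\ \mbox{ on }\partial M .
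\end{equation}

\begin{theorem}\label{thm-dir}
Let $M$ be a relatively compact domain in a K\"ahler manifold, with non-empty smooth strictly pseudoconvex boundary. Let $\chi$ be smooth and closed on $\bar M$. If \eqref{numk} holds for the compact subvarieties of $M$, then \eqref{dir} has a solution $u\in C^\infty(\bar M)$ for all $\varphi\in C^\infty(\partial M)$ and all positive $\psi\in C^\infty(\bar M)$. Otherwise it has no such solution for any data.
\end{theorem}

Much is known in top degree $k=n$. For the $J$-equation the criterion was conjectured by Lejmi--Sz\'ekelyhidi \cite{LS}. It was proved by Collins--Sz\'ekelyhidi \cite{CS} on toric manifolds, by G.~Chen \cite{Ch} under a uniform hypothesis, by Datar--Pingali \cite{DaP} on projective manifolds, and by Song \cite{So} in general. Further equations of top degree are treated in \cite{Ch,CLT,DaP,FM}, and their convexity in \cite{Lin}. Theorem \ref{thm-null} is modelled on the theorem of Collins--Tosatti \cite{CT} for $p=t^n$. For finiteness of destabilizing curves on surfaces, see \cite{KS}.

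For $k<n$, Murakami \cite{Mu} treated manifolds with Calabi symmetry and, for \eqref{numk}, semiample classes. The strongest result known to us is announced by Chen--Nie--Xu \cite{CNX}. It concerns projective manifolds, and for $k<n$ it assumes a uniform inequality like the one in Theorem \ref{thm-null}(b). We have not been able to consult the text of \cite{CNX}, and approximation by equations of top degree may also occur there.

\subsection{Sketch proof of Theorem \ref{thm-null}}

When $k<n$, admissible forms are not bounded from below. Their weak limits need not be quasi-plurisubharmonic, and so Siu's analyticity theorem does not apply to them. The proof has three ingredients.

First, the substitution $\lambda_i\mapsto\lambda_i/(1+\epsilon\lambda_i)$ turns $P$ into a polynomial $Q_\epsilon$ of top degree. It still satisfies \eqref{S}, and its admissible forms are bounded below by $-\epsilon^{-1}\omega$.

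Second, we use $Q_\epsilon$ to show that $\delta\omega$ can be subtracted from an admissible class in a weak sense. Here $\delta$ is a ratio of two intersection numbers, so it stays away from zero as $\epsilon\to0$. This gain pays for every approximation we make, and it is the reason why no uniform hypothesis is needed. The argument adapts the Cauchy--Schwarz device of Chiose \cite{Chi} and Popovici \cite{Po}, with a duality in the spirit of Lamari \cite{La}. It uses no ample divisor and no mass concentration on a diagonal.

Third, the resulting potential is quasi-plurisubharmonic. We smooth it away from an analytic set by the gluing method of B{\l}ocki--Ko{\l}odziej \cite{BK}, in the form used by G.~Chen \cite{Ch}. An induction on subvarieties, as in \cite{DP}, completes the proof.

When $\psi=0$ the ratio above vanishes on $M$ itself, and a further argument is required; see Lemma \ref{border}.

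\subsection{Some remarks on the hypotheses}

By Theorem \ref{thm-crit}, solvability depends on $\omega$ only through its class. The same holds for the cone of classes that contain a $k$-positive form, although $k$-positivity itself depends on the metric. By Theorem \ref{thm-null}(b), the strict inequalities \eqref{num} are automatically uniform.

Intersection numbers are available because the operator is a polynomial and $\omega,\chi$ are closed. We make no claim for the general concave operators or the non-K\"ahler metrics allowed in \cite{Sz,Yu1}.

\subsection*{Organization}
Section \ref{prelim} collects algebraic facts and the a priori estimate that we use. Section \ref{lemmas} contains the quantitative lemmas. Theorem \ref{thm-null} is proved in Section \ref{construction}, Theorems \ref{thm-quot} and \ref{thm-crit} in Section \ref{solving}, and Theorem \ref{thm-dir} in Section \ref{dirichlet}. Appendix \ref{app} checks the structure conditions for the examples.

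\section{Preliminaries}\label{prelim}

Condition \eqref{S} is assumed from now on. We write $P(A)$ for $P(\lambda(A))$, and $\dot P=\sum_i\partial_iP$. Note that $\dot P$ is again a linear combination of the $S_j$.

A set $\K\subset\R^d$ is called \emph{elliptic} if it is open, convex and symmetric, $\emptyset\ne\K\ne\R^d$, and $\K+\overline\Gamma_d\subset\K$. Its \emph{depth function} is
$$\rho_\K(\lambda)=\sup\{t:\lambda-t\one\in\K\}.$$
It is finite, $\K=\{\rho_\K>0\}$, and $\rho_\K(\lambda+t\one)=\rho_\K(\lambda)+t$. For a real $(1,1)$-form $A$ and a metric $\beta$, we write $\rho_\K(A;\beta)$ for its value at the eigenvalues $\lambda_\beta(A)$. We omit $\beta$ when it is clear. This function is concave and non-decreasing in $A$ (cf. \cite{CNS}).

We use the regularized maximum $\rmax_\eta$ of \cite[Lemma I.5.18]{Dem}. It is smooth, convex, symmetric and non-decreasing, commutes with the addition of constants, and lies between $\max$ and $\max+\eta$. An entry that is at least $2\eta$ below another entry may be deleted. The chain rule gives
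\begin{equation}\label{max}
\rho_\K\big(\theta+dd^c\rmax_\eta(h_1,\dots,h_m)\big)\ge\min_j\rho_\K(\theta+dd^ch_j).
\end{equation}

Let $\D_d\subset\R^d$ be the projection of $\D$ to the first $d$ coordinates. For $d\ge n-k$, let $P_d$ be the polarization of the derivative $p^{(n-d)}$ in $d$ variables. Then $P_{n-1}=n\,\partial_nP$, and
$$I_\chi(V)=\int_{V_{\rm reg}}P_d(\chi_u|_V)\,\omega^d\quad\mbox{for every smooth } u.$$

\begin{lemma}\label{alg}
The set $\D$ is elliptic, and the following hold.
\begin{enumerate}
\item[(a)] If $d>n-k$, then $P_d$ satisfies \eqref{S} with component $\D_d$. If $d\le n-k$, then $\D_d=\R^d$.
\item[(b)] In $\D$ we have $\partial_iP>0$, and all higher derivatives of $P$ are non-negative.
\item[(c)] $\Gamma_k+R_0\one\subset\D\subset\Gamma_k-R_0\one$ for some $R_0>0$.
\item[(d)] $a_k\,\rho_\D^k\le P\le\rho_\D\,\dot P$ in $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
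For large $R_0$, all coefficients in $P(\mu+R_0\one)=\sum_j p^{(j)}(R_0)S_j(\mu)/j!$ are positive. This gives the first inclusion in (c). Thus the open convex set $\D$ contains a translate of $\Gamma_n$, and so $\D+\overline\Gamma_n\subset\D$. It is clearly symmetric. If $\D=\R^n$, then $P$ would be positive and affine in each variable, hence constant. So $\D$ is elliptic.

Since $P$ is affine in $\lambda_n$, on $\D_{n-1}$ we have $\partial_nP(\lambda')=\lim_{t\to\infty}P(\lambda',t)/t$. Hence $\partial_nP$ is non-negative and log-concave there. It is a non-zero polynomial, so every point of $\D_{n-1}$ is the midpoint of two points of $\D_{n-1}$ where it is positive. Therefore $\partial_nP>0$ in $\D_{n-1}$.

Suppose that $\partial_nP(\lambda')>0$ at some $\lambda'\in\partial\D_{n-1}$. Then $P>0$ on $B\times(T,\infty)$ for a ball $B\ni\lambda'$ and a large $T$. This connected set meets $\D$, so it lies in $\D$. Then $\lambda'\in\D_{n-1}$, a contradiction. Thus $\D_{n-1}$ is a component of $\{P_{n-1}>0\}$. Iteration proves (a) and (b).

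We prove the second inclusion in (c) by induction on $k$; the case $k=1$ is clear. Let $\lambda\in\D$ and $\mu=\lambda+R\one$, with $R$ large and fixed. By induction, each vector $(\mu|i)$ obtained by deleting $\mu_i$ lies in $\Gamma_{k-1}$. Averaging over $i$ gives $\mu\in\Gamma_{k-1}$. Write $P(\lambda)=\sum b_jS_j(\mu)$, where $b_k=a_k$. For $s$ large, depending only on the $b_j$,
$$a_kS_k(\mu+s\one)=a_k\sum_j\binom kjs^{k-j}S_j(\mu)\ge P(\lambda)>0 .$$
Hence $\mu+s\one\in\Gamma_k$.

Finally, $\phi(t)=P(\lambda-\rho_\D(\lambda)\one+t\one)$ vanishes at $0$, has non-negative coefficients by (b), and has leading coefficient $a_k$. So $a_kt^k\le\phi(t)\le t\phi'(t)$ for $t\ge0$. Taking $t=\rho_\D(\lambda)$ gives (d).
\end{proof}

The next lemma is a form of \cite[Lemma 1.2]{CNS}; see \cite[Lemma 3.1]{Yu1} for a quantitative version.

\begin{lemma}\label{restr}
Let $A$ be a Hermitian form on $\mathbb C^n$, and let $W$ be a subspace of dimension $d$.
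\begin{enumerate}
\item[(a)] If $\lambda(A)\in\D$, then $\lambda(A|_W)\in\D_d$.
\item[(b)] If $\lambda(A|_W)\in\D_d$ and $H\ge0$ has kernel $W$, then $\lambda(A+KH)\in\D$ for all large $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the min-max principle, the eigenvalues of $A|_W$ dominate the $d$ smallest eigenvalues of $A$. This proves (a). For (b), the form $(A|_W-\epsilon\,{\rm Id})\oplus T\,{\rm Id}$ on $W\oplus W^\perp$ is admissible for small $\epsilon>0$ and large $T$. By Cauchy--Schwarz, $A+KH$ dominates it for large $K$.
\end{proof}

We use the following a priori estimate.

\begin{theorem}[\cite{Sz}, Theorem 2]\label{gabor}
Let $(Y,\beta)$ be a closed Hermitian manifold of dimension $n$. Let $\theta$ be a smooth real $(1,1)$-form and $h$ a smooth function. Let $f$ be smooth, symmetric and concave on an open symmetric convex cone $\Gamma$, where $\Gamma_n\subset\Gamma\ne\R^n$. Assume that $f_i>0$, that $\sup_{\partial\Gamma}f<\inf h$, and that $f(t\mu)\to\sup_\Gamma f$ as $t\to\infty$ for each $\mu\in\Gamma$. Assume also that $0$ is a $\mathcal C$-subsolution, that is, $(\lambda(\theta(x))+\Gamma_n)\cap\{f=h(x)\}$ is bounded for each $x$. Then smooth solutions of
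$$f(\lambda(\theta_u))=h,\qquad\sup u=0,$$
satisfy an a priori $C^{2,\alpha}$ bound.
\end{theorem}

As in the continuity arguments of \cite{Sz}, the bound is uniform when $(\theta,h)$ ranges over a $C^\infty$-compact family on which the hypotheses hold.

\begin{proposition}\label{cont}
Let $(M,\omega)$ be closed. Let $\theta_s$, $0\le s\le1$, be a smooth family of admissible forms, not necessarily closed. Let $g_s>0$ be a smooth family of functions, with $g_0$ a constant multiple of $P(\theta_0)$. Suppose that $|b|$ is bounded a priori for smooth admissible solutions $(u,b)\in C^\infty(M)\times\R$ of
\begin{equation}\label{path}
P(\theta_s+dd^cu)=e^bg_s .
\end{equation}
Then \eqref{path} has such a solution for every $s$.

In particular, if $\theta$ is closed and admissible, then $P(\theta_u)=\psi$ has a smooth admissible solution whenever $\psi>0$ is smooth and $\int\psi\,\omega^n=\int P(\theta)\,\omega^n$.
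\end{proposition}

\begin{proof}
For $k=1$ the equation is linear, so let $k\ge2$. Take logarithms in \eqref{path}. The linearization is $(v,a)\mapsto\mathcal Lv-a$, where $\mathcal L$ is elliptic and has no zeroth order term. With the normalization $\int v\,\omega^n=0$, it has index zero and is injective by the maximum principle. This gives openness.

For closedness, fix a large $L$. For $\mu\in\R^n$, let $f(\mu)$ be the unique number $\sigma$ such that
$$\mu-(L+\sigma)\one\in\D,\qquad \log P(\mu-(L+\sigma)\one)=\sigma .$$
By Lemma \ref{alg}(b), $f$ is well defined and smooth, and $f_i>0$. Its hypograph is convex by \eqref{S}, so $f$ is concave. By Lemma \ref{alg}(c) and (d), we have $f\le R_0-L$ on $\partial\Gamma_k$, and $f(t\mu)\to\infty$ for $\mu\in\Gamma_k$.

With $h=b+\log g_s$, equation \eqref{path} becomes
$$f\big(\lambda(\theta_s+(L+h)\omega+dd^cu)\big)=h .$$
Choose $L$ so that $R_0-L$ is smaller than the a priori lower bound of $h$. For $\lambda\in\D$ and $\nu\in\Gamma_n$ we have $P(\lambda+\nu)\ge\sum\nu_i\partial_iP(\lambda)$. Hence $0$ is a $\mathcal C$-subsolution, and Theorem \ref{gabor} applies with $\Gamma=\Gamma_k$. Limits of solutions are admissible because $P=0$ on $\partial\D$. They are smooth by Schauder theory.

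For the last assertion take $\theta_s=\theta$ and $g_s=(1-s)P(\theta)+s\psi$. Then $b=0$ by Stokes' theorem.
\end{proof}

\section{Quantitative Lemmas}\label{lemmas}

In this section $P$ is any polynomial in $d$ variables that satisfies \eqref{S}, and $\D$ is its component. Later it will be one of the $P_d$.

\begin{lemma}\label{mobius}
For $\epsilon>0$ put $\tau_\epsilon(\lambda)_i=\lambda_i/(1+\epsilon\lambda_i)$ and
$$Q_\epsilon(\lambda)=P(\tau_\epsilon(\lambda))\prod_{i=1}^d(1+\epsilon\lambda_i).$$
For small $\epsilon$, $Q_\epsilon$ is the polarization of a polynomial of degree $d$ with positive leading coefficient. It satisfies \eqref{S}, with component
$$\Q_\epsilon=\{\lambda:\ \lambda_i>-1/\epsilon\mbox{ for all }i,\ \ \tau_\epsilon(\lambda)\in\D\}\subset\D .$$
Every compact subset of $\D$ lies in $\Q_\epsilon$ for all small $\epsilon$. The coefficients of $Q_\epsilon$ are polynomials in $\epsilon$, and $Q_0=P$.
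\end{lemma}

\begin{proof}
The function $Q_\epsilon$ is symmetric and affine in each variable, so it is a linear combination of the $S_j$. The coefficient of $S_d$ is $\epsilon^dP(\epsilon^{-1}\one)$. If $\epsilon^{-1}\one\in\D$, this coefficient is positive and $\Q_\epsilon$ contains $t\one$ for large $t$.

On $(-1/\epsilon,\infty)$, the function $t/(1+\epsilon t)$ is increasing, concave and at most $\min(t,1/\epsilon)$. The set $\D$ is elliptic, and $\log P$ is concave and increasing on it. It follows that $\Q_\epsilon$ is convex and contained in $\D$, and that $\log Q_\epsilon$ is concave on $\Q_\epsilon$.

The sum of the coordinates is bounded below on $\D$, by Lemma \ref{alg}(c). Hence $\tau_\epsilon$ is bounded on $\Q_\epsilon$, and $\lambda_i>-1/\epsilon$ on its closure. Therefore $\tau_\epsilon(\partial\Q_\epsilon)\subset\partial\D$. So $Q_\epsilon=0$ on $\partial\Q_\epsilon$, and $\Q_\epsilon$ is a component of $\{Q_\epsilon>0\}$. The remaining assertions are clear.
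\end{proof}

A lower bound on the eigenvalues allows us to change the metric.

\begin{lemma}\label{metric}
Let $\K\subset(-R,\infty)^d$ be elliptic, with $R>0$, and suppose that $\rho_\K(A;\beta)\ge0$. Let $\beta'$ be another metric.
\begin{enumerate}
\item[(a)] If $\beta'\le\beta$, then $\rho_\K(A+R(\beta-\beta');\beta')\ge0$.
\item[(b)] If $(1+\kappa)^{-1}\beta\le\beta'\le(1+\kappa)\beta$, then $\rho_\K(A;\beta')\ge-C\kappa$, where $C$ depends only on $\K$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_\beta(A)$, and note that $A+R\beta\ge0$. In case (a), the min-max principle gives $\lambda_{\beta'}(A+R\beta)\ge\lambda+R\one$, which is the claim.

In case (b) it gives $\lambda_{\beta'}(A+R\beta)\ge(\lambda+R\one)/(1+\kappa)$. Hence
$$\lambda_{\beta'}(A)\ge\frac{\lambda}{1+\kappa}-2R\kappa\one .$$
Fix $t_0>0$ with $t_0\one\in\K$. By convexity $(\lambda+\kappa t_0\one)/(1+\kappa)\in\overline\K$. So we may take $C=2R+t_0$.
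\end{proof}

\begin{definition}\label{mean}
Let $(Y,\beta)$ be a closed connected K\"ahler manifold of dimension $d$, and let $\K\subset(-R,\infty)^d$ be elliptic. A closed real $(1,1)$-form $\theta$ has \emph{mean $\K$-depth at least $\delta$} if the following holds. For every smooth $g>0$ with $\int g\,\beta^d=1$, there is a smooth $u$ such that
$$\theta_u\ge-(R+1)\beta,\qquad\int_Y\rho_\K(\theta_u)\,g\,\beta^d\ge\delta .$$
\end{definition}

\begin{lemma}\label{gain}
Let $\theta$ be closed, with $\lambda(\theta)\in\Q_\epsilon$ everywhere on $Y$. Take $R=1/\epsilon$. Then $\theta$ has mean $\Q_\epsilon$-depth at least
$$\int_YQ_\epsilon(\theta)\,\beta^d\Big/\int_Y\dot Q_\epsilon(\theta)\,\beta^d .$$
\end{lemma}

\begin{proof}
Let $v$ be the numerator. By Proposition \ref{cont} we can solve $Q_\epsilon(\theta_u)=vg$ with $\lambda(\theta_u)\in\Q_\epsilon$. Lemma \ref{alg}(d) and Cauchy--Schwarz give
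\begin{equation}\label{cs}
\int\rho_{\Q_\epsilon}(\theta_u)\,g\,\beta^d\ \ge\ v\int\frac{g^2\,\beta^d}{\dot Q_\epsilon(\theta_u)}\ \ge\ \frac{v}{\int\dot Q_\epsilon(\theta_u)\,\beta^d}.
\end{equation}
The last integral does not depend on $u$.
\end{proof}

\section{Construction of Admissible Forms}\label{construction}

We first pass from mean depth to pointwise depth away from an analytic set.

\begin{proposition}\label{reg}
In the setting of Definition \ref{mean}, let $\theta$ have mean $\K$-depth at least $\delta>0$. Then there is a proper analytic subset $E\subset Y$ with the following property. For every open $U\supset E$ and every $L>0$, there is $v\in C^\infty(Y)$ such that
$$v\ge L\ \mbox{ on }Y\setminus U,\qquad\rho_\K(\theta_v)\ge\delta/2\ \mbox{ on }\{v>0\}.$$
\end{proposition}

\begin{proof}
{\bf Step 1: a current.} Let $\mathcal P$ be the set of quasi-plurisubharmonic functions $\Phi$ with $\int\Phi\,\beta^d=0$ and $\theta+dd^c\Phi\ge-(R+1)\beta$. It is convex, and it is compact in $L^1$.

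A \emph{test pair} $(a,b)$ consists of a smooth semipositive $(d-1,d-1)$-form $a$ and a smooth real $(d,d)$-form $b$, such that at each point $A\wedge a\ge b$ whenever $\lambda(A)\in\K$. Test pairs form a convex cone. They satisfy $A\wedge a-b\ge\rho_\K(A)\,\beta\wedge a$ for every $A$. Each pair defines a continuous affine function on $\mathcal P$,
$$\ell_{a,b}(\Phi)=\int_Y\big((\theta-\delta\beta+dd^c\Phi)\wedge a-b\big).$$

For $\tau>0$, apply Definition \ref{mean} with $g\beta^d$ proportional to $\beta\wedge a+\tau\beta^d$. We obtain a smooth $u\in\mathcal P$ with
$$\ell_{a,b}(u)\ge\int(\rho_\K(\theta_u)-\delta)\,\beta\wedge a\ge-\tau\int(\rho_\K(\theta_u)-\delta)\,\beta^d\ge-C\tau .$$
The last step uses $\rho_\K\le S_1+R$, so $C$ is independent of $\tau$. Hence $\max_{\mathcal P}\ell_{a,b}\ge0$ for every test pair.

Given finitely many such functions $\ell_1,\dots,\ell_m$, the image of $\mathcal P$ under $(\ell_1,\dots,\ell_m)$ is compact and convex. It meets $[0,\infty)^m$, since otherwise separation would give a non-negative combination of the $\ell_i$ with negative maximum. By compactness there is $\Phi\in\mathcal P$ with
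\begin{equation}\label{weak}
\ell_{a,b}(\Phi)\ge0\quad\mbox{for all test pairs.}
\end{equation}

{\bf Step 2: local smoothing.} Choose finitely many charts $z^j$, each defined near a closed ball $\{|z^j|\le3\}$, such that the balls $B_j'=\{|z^j|<1\}$ cover $Y$. Put $B_j=\{|z^j|<2\}$. Let $\zeta\ge0$ be a smooth radial kernel of integral one, supported in $\{1/2\le|z|\le1\}$. Let $\Phi_{j,r}$ be the convolution of $\Phi$ with $\zeta_r=r^{-2d}\zeta(\cdot/r)$ in the $j$-th chart. We claim that
\begin{equation}\label{moll}
\rho_\K(\theta+dd^c\Phi_{j,r})\ge\delta-Cr\quad\mbox{on }\bar B_j .
\end{equation}

Fix $x\in\bar B_j$, and regard $\beta'=\beta(x)$ as a form with constant coefficients. The set $\{A:\rho_\K(A;\beta')\ge0\}$ is an intersection of half-spaces $\{A\wedge a_0\ge b_0\}$ with $a_0\ge0$. By Lemma \ref{metric}(b), each of these gives a test pair
$$\zeta_r(\cdot-x)\,\big(a_0,\ b_0-Cr\,\beta'\wedge a_0\big).$$
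By \eqref{weak}, the convolution of $\theta-\delta\beta+dd^c\Phi$ has depth at least $-Cr$ at $x$. Since $\theta$ and $\beta$ are smooth, \eqref{moll} follows.

{\bf Step 3: comparison of charts.} Add a smooth function to $\Phi$ to obtain a plurisubharmonic function $w_j\le0$ near $\{|z^j|\le3\}$. For $x\in\bar B_j$ and $r\le1$, let $m_j(x,r)$ be the supremum of $w_j$ on the $z^j$-ball of radius $r$ about $x$. It is continuous in $x$, and it is convex and non-decreasing in $\log r$. Hence
\begin{equation}\label{slope}
\frac{m_j(x,r)-m_j(x,r')}{\log(r/r')}\le\frac{m_j(x,r)}{\log r}\qquad(r'<r<1).
\end{equation}
As $r\downarrow0$, the right side decreases to the Lelong number $\nu(\Phi,x)$.

Let $w$ be any subharmonic function, with supremum $m(r)$ on the ball of radius $r$ about $x$. Apply Poisson's inequality to $w-m(r)\le0$ on the spheres of radii between $r/2$ and $r$. This gives
\begin{equation}\label{harnack}
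m(r)-C_d\big(m(r)-m(r/4)\big)\le(w*\zeta_r)(x)\le m(r).
\end{equation}

We claim that there is $C_1$, depending only on the charts, such that for every $c>0$, all sufficiently small $r$, and all $x\in\bar B_j\cap\bar B_i$,
\begin{equation}\label{compare}
\Phi_{j,r}(x)\ge3c\log r\quad\Longrightarrow\quad\Phi_{i,r}(x)\ge\Phi_{j,r}(x)-C_1c .
\end{equation}
Choose $\Lambda\ge1$ such that a small ball of radius $r$ in one chart lies between the balls of radii $r/\Lambda$ and $\Lambda r$ in any other. The hypothesis of \eqref{compare} gives $m_j(x,\Lambda r)\ge3c\log r-C$. By \eqref{slope}, for small $r$,
$$D:=m_j(x,\Lambda r)-m_j\big(x,r/(4\Lambda)\big)\le4c\log(4\Lambda^2).$$
Now apply \eqref{harnack} to $w_j$ in both charts. Its convolution at $x$ is at most $m_j(x,r)$ in the $j$-th chart. It is at least $m_j(x,r)-(C_d+1)D$ in the $i$-th chart. The two convolutions of the smooth function $w_j-\Phi$ differ by $O(r)$. This proves \eqref{compare}.

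{\bf Step 4: gluing.} Choose $\kappa>0$ with $\kappa\,dd^c|z^j|^2\le\frac\delta4\beta$ on every $\bar B_j$, and put $c=\kappa/C_1$. By Siu's theorem \cite{Siu},
$$E=\{x:\nu(\Phi,x)\ge c\}$$
is a proper analytic subset. Put $h_j=\Phi_{j,r}-\kappa|z^j|^2$. Let $H(x)$ be the regularized maximum $\rmax_{\kappa/2}$ of the constant $3c\log r+2\kappa$ and the numbers $h_j(x)$ with $x\in B_j$.

Let $x\in\partial B_j$, and choose $i$ with $x\in B_i'$. If $h_j(x)\ge3c\log r$, then \eqref{compare} gives $h_i(x)\ge h_j(x)+2\kappa$. Otherwise the constant entry exceeds $h_j(x)+2\kappa$. In both cases $h_j$ may be deleted near $x$. So $H$ is smooth on $Y$.

Put $v=H-3c\log r-4\kappa$. On $\{v>0\}$ the constant entry may be deleted. There \eqref{max} and \eqref{moll} give $\rho_\K(\theta_v)\ge\delta/2$ for small $r$.

On the compact set $\bar B_j\setminus U$ we have $\nu(\Phi,\cdot)<c$. By monotonicity and compactness, $m_j(\cdot,r)\ge c\log r$ on this set for small $r$. By \eqref{slope} and \eqref{harnack}, $v\ge-2c\log r-C$ on $Y\setminus U$. This exceeds $L$ when $r$ is small.
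\end{proof}

Next we treat a subvariety, which may be singular.

\begin{proposition}\label{subvar}
Let $V$ be a subvariety of dimension $d>n-k$. Suppose that $\chi$ is nef along $V$ and $I_\chi(V)>0$. Let $E_0\subsetneq V$ be analytic. Then there are $\delta_V>0$ and an analytic set $E\subsetneq V$, containing $E_0\cup V_{\rm sing}$, with the following property. For every neighbourhood $U$ of $E$ in $V$ and every $L>0$, there is $v\in C^\infty(V\setminus E)$ that tends to $-\infty$ at $E$ and satisfies
$$v\ge L\ \mbox{ on }V\setminus U,\qquad\rho_{\D_d}(\chi|_V+dd^cv)\ge\delta_V\ \mbox{ on }\{v>0\}.$$
\end{proposition}

\begin{proof}
Let $\pi:Y\to V$ be a resolution obtained by blowing up smooth centres over $V_{\rm sing}$. Subtracting suitable small multiples of the curvature forms of the exceptional divisors from $\pi^*\omega$ gives a K\"ahler form $\hat\beta$ on $Y$. Over $V_{\rm reg}$ we have $\hat\beta=\pi^*\omega+dd^c\phi_0$, where $\phi_0\le0$ is smooth there.

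Let $Q_\epsilon$ and $\Q_\epsilon$ be obtained from $P_d$ by Lemma \ref{mobius}. The number $J=\int_V\dot P_d(\chi|_V)\,\omega^d$ is non-negative, because $\chi$ is nef. Put
$$\delta=\frac{I_\chi(V)}{J+1}.$$
We choose three parameters $t,\epsilon,s$, in this order.

First fix $t\in(0,\delta/8]$ so small that
\begin{equation}\label{ratio}
I_{\chi+t\omega}(V)>\delta\int_V\dot P_d\big((\chi+t\omega)|_V\big)\,\omega^d .
\end{equation}
Choose $u_t$, with $u_t\le0$ on $V$, such that $\chi^t=\chi+t\omega+dd^cu_t$ is admissible along $V$. Choose $K>0$ with $\chi^t\le K\omega$ along $V$. For $s>0$ put
$$\beta=\pi^*\omega+s\hat\beta,\qquad\theta=\pi^*\chi^t+Ks\hat\beta .$$
These are the restrictions of $\omega\oplus s\hat\beta$ and $\chi^t\oplus Ks\hat\beta$ to the graph of $d\pi$. So the eigenvalues $\lambda_\beta(\theta)$ are at most $K$, and they dominate the $d$ smallest eigenvalues of $\chi^t$. Hence they lie in a compact subset of $\D_d$ that does not depend on $s$.

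The integrals $\int_YQ_\epsilon(\theta)\beta^d$ and $\int_Y\dot Q_\epsilon(\theta)\beta^d$ are polynomials in $(\epsilon,s)$. Their values at $(0,0)$ are the two integrals in \eqref{ratio}. We can therefore fix $\epsilon$ such that, for all small $s$, we have $\lambda_\beta(\theta)\in\Q_\epsilon$ and the ratio in Lemma \ref{gain} exceeds $\delta$. Put $R=1/\epsilon$. Finally, fix such an $s$ with $(K+R)s\le\delta/8$.

Lemma \ref{gain} and Proposition \ref{reg} give an analytic set $E_Y\subsetneq Y$. Put $E=E_0\cup V_{\rm sing}\cup\pi(E_Y)$. There is a quasi-plurisubharmonic function on $Y$ with logarithmic poles along $\pi^{-1}(E)$ that is smooth elsewhere \cite[Lemma 2.1]{DP}. Adding a small multiple of it to $\phi_0$, we obtain $\phi\le0$ that tends to $-\infty$ at $\pi^{-1}(E)$ and satisfies
$$\pi^*\omega+dd^c\phi\ge\hat\beta/2\quad\mbox{on }Y\setminus\pi^{-1}(E)\simeq V\setminus E .$$

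Let $v_0$ be given by Proposition \ref{reg} for $\pi^{-1}(U)$ and a large constant $L_0$. Put $v=v_0+u_t+\frac\delta4\phi$ on $V\setminus E$. Then $v\ge L$ outside $U$ if $L_0$ is large, and $\{v>0\}\subset\{v_0>0\}$. On $\{v>0\}$, Lemma \ref{metric}(a) shows that the form
$$A=\theta+dd^cv_0-\tfrac\delta2\beta+Rs\hat\beta$$
has its eigenvalues with respect to $\omega|_V$ in $\overline{\Q_\epsilon}\subset\overline{\D_d}$. By the choice of $t$ and $s$,
$$A\le\chi+dd^c(v_0+u_t)-\tfrac{3\delta}8\omega+\tfrac\delta8\hat\beta\le\chi+dd^cv-\tfrac\delta8\omega .$$
So we may take $\delta_V=\delta/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-null}]
We first prove the following claim: \emph{there are $\delta>0$ and a finite union $N'$ of null subvarieties of $Z$ such that {\rm(a)} holds with $N'$ in place of $N$.} Descending chains of compact analytic sets are finite, so we may assume the claim for all proper analytic subsets of $Z$.

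If every irreducible component of $Z$ is null, take $N'=Z$. The claim is then the definition of nefness. Otherwise, let $V$ be a component that is not null, of dimension $d$. Let $Z_0$ be the union of the other components, and put $E_0=V\cap Z_0$. If $d>n-k$, then $I_\chi(V)\ge0$ by nefness and Lemma \ref{restr}(a), and so $I_\chi(V)>0$. In this case we take $E$ and $\delta_V$ from Proposition \ref{subvar}. If $d\le n-k$, we put $E=E_0\cup V_{\rm sing}$ and $\delta_V=1$.

Let $N'$ and $\delta$ be given by the claim for $Z_1=Z_0\cup E$. We may assume that $\delta<\delta_V$. Let $\gamma\le\delta$ be continuous on $Z$ and negative on $N'$. There is $u_1\in C^\infty(M)$ with $\rho_\D(\chi_{u_1})>\gamma$ on $Z_1$. The same inequality then holds on a neighbourhood $U$ of $E$ in $V$. We normalize $u_1$ so that $u_1\ge3$ on $Z$.

If $d\le n-k$, put $w=u_1$. If $d>n-k$, take $v$ from Proposition \ref{subvar} with $L=\max_Zu_1+3$, and put $w=\rmax_1(v,u_1)$ on $V\setminus E$. Near a point outside $U$ we have $w=v$. A point where $v\le0$ lies in $U$, and $w=u_1$ near it. At the remaining points, both functions have depth greater than $\gamma$ on $V$. By Lemma \ref{restr}(a) and \eqref{max}, we have in all cases
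\begin{equation}\label{onV}
\lambda\big((\chi_w-\gamma\omega)|_V\big)\in\D_d\quad\mbox{on }V\setminus E .
\end{equation}
The function $w-u_1$ has compact support in $V\setminus E$, which is a closed submanifold of $M\setminus Z_1$. So $w$ extends to a smooth function on $M$ that equals $u_1$ near $Z_1$.

Let $h=\sum_j\xi_j\sum_i|f_{ji}|^2$. Here the $f_{ji}$ are local generators of the ideal of $Z$, and the $\xi_j\ge0$ are cut-off functions with sum one on $Z$. At points of $Z$ the form $dd^ch$ is semipositive. At points of $V\setminus E$ its kernel is $T^{1,0}V$. Consider the sets
$$\{x\in Z:\rho_\D(\chi_{w+Kh})>\gamma\},\qquad K>0 .$$
They are open and increase with $K$. By \eqref{onV} and Lemma \ref{restr}(b), they cover $Z$. So one of them equals $Z$, and the claim follows.

Now let $W\subset Z$ be a subvariety of dimension $d>n-k$ with $W\not\subset N'$. Apply the claim to
$$\gamma_t=\min\{\delta,\ t^{-1}\operatorname{dist}(\cdot,N')-t\},\qquad t>0,$$
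where $\gamma_t=\delta$ if $N'=\emptyset$. The leading coefficient of $p^{(n-d)}$ is at least $a_k$. By Lemmas \ref{restr}(a) and \ref{alg}(d),
$$I_{\chi+t\omega}(W)\ge a_k\int_W(\gamma_t+t)^{k-n+d}\,\omega^d .$$
Letting $t\to0$ gives $I_\chi(W)\ge a_k\delta^{k-n+d}\int_W\omega^d$. Thus $W$ is not null. Hence $N=N'$, and (b) holds.
\end{proof}

\begin{corollary}\label{deform}
Let $Z\subset M$ be a compact analytic set. Let $\chi_s$, $0\le s\le1$, be a continuous path of closed forms, with $\chi_0$ positive along $Z$. Suppose that $I_{\chi_s}(V)>0$ for all $s$ and all subvarieties $V\subset Z$ with $\dim V>n-k$. Then $\chi_1$ is positive along $Z$. In particular, $\chi$ is positive along $Z$ if \eqref{num} holds for all $t\ge 0$ and all such $V$.
\end{corollary}

\begin{proof}
The set of $s$ for which $\chi_s$ is positive along $Z$ is open. At a limit point of this set $\chi_s$ is nef, hence positive by Theorem \ref{thm-null}. For the last assertion, note that $\chi+t\omega$ is admissible along $Z$ for large $t$.
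\end{proof}

\section{Solving Equations}\label{solving}

In this section $M$ is closed.

\begin{proof}[Proof of Theorem \ref{thm-crit}(a)]
Necessity follows from Lemma \ref{restr}(a). Sufficiency is Corollary \ref{deform} with $Z=M$. The equation is then solved by Proposition \ref{cont}.
\end{proof}

The case $\psi=0$ rests on the following proposition.

\begin{proposition}\label{zero}
Assume \eqref{N} and $I_\chi(M)=0$. There is a smooth $u$ with $\lambda(\chi_u)\in\partial\D$ if and only if $\chi$ is nef along $M$ and $I_\chi(V)>0$ whenever $n-k<\dim V<n$.
\end{proposition}

For $k=1$ this is the solvability of the Poisson equation. So we assume $k\ge2$, and we introduce the elliptic set
$$\hat\D=\{\lambda\in\R^n:(\lambda|i)\in\D_{n-1}\mbox{ for all }i\}.$$
Since $P_{n-1}=n\,\partial_nP$ vanishes on $\partial\D_{n-1}$, condition \eqref{N} gives $\overline\D\subset\hat\D$.

Lemma \ref{gain} yields no gain in the limit when $I_\chi(M)=0$. We obtain one for the larger set $\hat\D$, by allowing a loss where the density $g$ is small.

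\begin{lemma}\label{border}
Assume \eqref{N} and $k\ge2$. There is $\delta>0$, depending only on $p$, $\omega$ and $[\chi]$, with the following property. Let $0<t\le1$, and let $\theta\in[\chi+t\omega]$ be admissible. Then, for all small $\epsilon$, the form $\theta$ has mean $\K$-depth at least $\delta$, where $R=1/\epsilon$ and $\K=\hat\D\cap(-R,\infty)^n$.
\end{lemma}

\begin{proof}
Integrals and densities are taken with respect to the probability measure proportional to $\omega^n$. Take $\epsilon\le1$ so small that $\lambda(\theta)\in\Q:=\Q_\epsilon$. Note that $\Q\subset\K$. Write $Q=Q_\epsilon$ and $Q^{(j)}=(\sum_i\partial_i)^jQ$. The constants $C_0$, $C_1$, $c_0$ below do not depend on $t$, $\theta$ or $\epsilon$.

Consider any form $A=\theta_u+\eta\omega$ with $\lambda(A)\in\Q$, where $\eta$ is a smooth function and $0\le\eta\le1$. By Lemma \ref{alg}(b) and Stokes' theorem,
\begin{equation}\label{mass}
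Q^{(j)}(A)\ge0,\qquad\int Q^{(j)}(A)\le\int Q^{(j)}(\theta_u+\omega)\le C_0\qquad(j\ge0).
\end{equation}
Since $\Q\subset\Gamma_2-R_0\one$, the norm of $A+R_0\omega$ is at most its trace. So the integral of $|\lambda(A)|$ is bounded. Hence $|\lambda(A)|\le C_1$ on a set of measure at least $3/4$. The compact set $\overline\D\cap\{|\lambda|\le C_1\}$ lies in $\hat\D$, and $\dot P>0$ on it. Thus, for small $\epsilon$,
\begin{equation}\label{good}
\dot Q(A)\ge c_0\ \mbox{ and }\ \rho_\K(A)\ge c_0\ \mbox{ on a set of measure at least }3/4,
\end{equation}
where $c_0>0$. Put
$$\tau=\frac{c_0}{32C_0},\qquad\eta_0=\min\Big\{1,\frac{c_0}{8C_0}\Big\}.$$
Let $g>0$ be smooth with $\int g=1$.

{\bf Case I}: the set $\{g\ge\tau\}$ has measure at least $1/2$. Take $u=0$. Since $\rho_\K(\theta)>0$ everywhere, \eqref{good} gives $\int\rho_\K(\theta)g\ge c_0\tau/4$.

{\bf Case II}: the set $\{g\le\tau\}$ has measure at least $1/2$. Choose a smooth $\eta$ with $0\le\eta\le\eta_0$, equal to $\eta_0$ on $\{g\le\tau\}$ and to $0$ on $\{g\ge2\tau\}$. Put $v=\int Q(\theta)>0$. For $0\le s\le1$, consider
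$$Q(A)=e^b\big((1-s)Q(\theta)/v+sg\big),\qquad A=\theta_u+s\eta\omega,\quad\lambda(A)\in\Q .$$
For any solution, $e^b=\int Q(A)\le C_0$. Stokes' theorem and Taylor's formula give
$$v=\int Q(A-s\eta\omega)=e^b-s\int\eta\,\dot Q(A)+\sum_{j\ge2}\frac1{j!}\int(-s\eta)^jQ^{(j)}(A).$$
By \eqref{mass} and \eqref{good},
$$e^b\ge v+\tfrac14sc_0\eta_0-C_0s^2\eta_0^2\ge v+\tfrac18sc_0\eta_0 .$$
So Proposition \ref{cont} provides a solution at $s=1$. It satisfies $\theta_u\ge-(R+1)\omega$. Arguing as in \eqref{cs} and using \eqref{mass}, we obtain
$$\int\rho_\K(\theta_u)g\ge\int\rho_\Q(A)g-\int\eta g\ge\frac{e^b}{C_0}-2\tau\eta_0\ge2\tau\eta_0 .$$

The lemma follows with $\delta=\min\{c_0\tau/4,\,2\tau\eta_0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Suppose that $\lambda(\chi_u)\in\partial\D$. Then $\chi$ is nef. Since $\partial\D\subset\hat\D$, the proof of Lemma \ref{restr}(a) shows that $\chi_u$ has eigenvalues in $\D_d$ on every subspace of dimension $d<n$. This proves necessity.

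For sufficiency, we first construct a $\mathcal C$-subsolution. Let $\delta$ be as in Lemma \ref{border}, and fix $0<t<\min\{1,\delta/2\}$. Choose an admissible $\theta=\chi+t\omega+dd^cu_t$ with $u_t\le0$. Lemma \ref{border} and Proposition \ref{reg} give an analytic set $E\subsetneq M$. It contains no null subvariety. By Theorem \ref{thm-null}, there is $u_1\ge3$ such that $\chi_{u_1}$ is admissible on a neighbourhood $U$ of $E$.

Take $v$ from Proposition \ref{reg} with $v+u_t\ge u_1+3$ outside $U$. On $\{v>0\}$ we have $\rho_{\hat\D}(\chi_{v+u_t})\ge\delta/2-t>0$. As in the proof of \eqref{onV}, the form
$$\underline\chi=\chi+dd^c\rmax_1(v+u_t,\,u_1)$$
has eigenvalues in $\hat\D$ everywhere. Fix $\kappa>0$ with $\rho_{\hat\D}(\underline\chi)>3\kappa$.

Write $\rho=\rho_\D$. By \eqref{N} and the implicit function theorem, $\rho$ is smooth on $\R^n$ and $\rho_i>0$. By Lemma \ref{alg}(c), $\rho\le R_0$ on $\partial\Gamma_k$, and $\rho(t\mu)\to\infty$ for $\mu\in\Gamma_k$. For large $T$ and each coordinate vector $e_i$, we have $\rho(\lambda(\underline\chi)+Te_i)>3\kappa$. So Theorem \ref{gabor} applies to the equation $\rho(\chi_u)=h$ whenever $|h|\le2\kappa$. Here we take $f=\rho-L$ on $\Gamma_k$ and the background form $\underline\chi+L\omega$, with $L$ large.

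For $t>0$, Proposition \ref{cont} gives $\chi'\in[\chi]$ such that $\chi'+t\omega$ is admissible and $P(\chi'+t\omega)$ is constant. This constant tends to $0$ with $t$, because $I_\chi(M)=0$. By Lemma \ref{alg}(d), we can fix $t$ so small that $|\rho(\chi')|\le\kappa$. Consider
$$\rho(\chi'+dd^cu)=(1-s)\rho(\chi')+b,\qquad0\le s\le1 .$$
Evaluating at a maximum and at a minimum of $u$ gives $|b|\le\kappa$. So the right side is at most $2\kappa$ in absolute value. The continuity method, as in Proposition \ref{cont}, yields a smooth $u$ with $\rho(\chi_u)\equiv b$.

If $b>0$, then $I_\chi(M)>0$, a contradiction. If $b<0$, nefness gives $u'$ with $\rho(\chi_{u'})>b$ everywhere. This is impossible at a minimum of $u-u'$. Hence $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}(b)]
By part (a), $\chi$ is nef along $M$ if and only if \eqref{num} holds for all $t>0$. The assertion now follows from Proposition \ref{zero}.
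\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quot}]
Take $p=ct^k-t^l$, so that $I_\chi(M)=0$. By Lemma \ref{ex1}, conditions \eqref{S} and \eqref{N} hold, and $\partial\D=\Gamma_k\cap\{P=0\}$. A solution as in (1) satisfies (2), by \eqref{N}. The converse is \cite[Corollary 3]{Sz}. Proposition \ref{zero} shows that (1) implies (3).

Assume (3). Let $V$ have codimension $m$, with $0\le m<k$. Denote the left and right sides of the inequality in (3) by $A_V$ and $B_V$, where $B_V=0$ if $m>l$. Since $\chi$ is $k$-positive, Lemma \ref{restr}(a) for $t^k$ gives $A_V>0$. Thus $A_V>B_V$ for $V\ne M$, while $A_M=B_M$. It follows that
$$I_{s\chi}(V)=s^{l-m}\big(s^{k-l}A_V-B_V\big)>0\qquad\mbox{for }s\ge1,\ (s,V)\ne(1,M).$$
For large $s$, the form $s\chi$ is admissible by Lemma \ref{alg}(c). By Corollary \ref{deform}, $s\chi$ is positive along $M$ for every $s>1$. So $\chi$ is nef, and Proposition \ref{zero} gives (1).
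\end{proof}

\section{The Dirichlet problem on K\"ahler manifolds with strictly pseudoconvex boundary}\label{dirichlet}

Let the data in \eqref{dir} be smooth, with $\psi>0$. By Collins--Picard \cite{CP} (see also \cite{Yu3}), the problem has a smooth solution provided that there is $\underline u\in C^\infty(\bar M)$ with
\begin{equation}\label{sub}
\lambda(\chi_{\underline u})\in\Gamma_k,\quad S_k(\chi_{\underline u})\ge\psi\ \mbox{ in }\bar M,\qquad\underline u=\varphi\ \mbox{ on }\partial M .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-dir}]
If a solution exists, then \eqref{numk} holds by Lemma \ref{restr}(a). Conversely, assume \eqref{numk}.

Let $r_0$ be a defining function of $M$ that is strictly plurisubharmonic near $\partial M$. By Grauert's theorem \cite{Gr}, a slightly larger domain $\{r_0<\epsilon\}$ is holomorphically convex. Its Remmert reduction is biholomorphic outside a compact analytic set $Z$ without isolated points. The maximum principle for $r_0$ gives $Z\subset M$.

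The polynomial $p=t^k-\max\psi$ satisfies \eqref{S} by Lemma \ref{ex1}. Since $\dim Z<n$, its inequalities \eqref{num} on $Z$ are exactly \eqref{numk}. By Corollary \ref{deform}, there is $u_0$ such that $\chi_{u_0}$ is $k$-positive and $S_k(\chi_{u_0})>\max\psi$ on a neighbourhood $U\subset\subset M$ of $Z$. Modify $u_0$ away from $\bar U$ so that it is smooth on $\bar M$ and equals $\varphi$ on $\partial M$.

There are finitely many holomorphic functions $f_i$ near $\bar M$ whose differentials span the cotangent space at each point of $\bar M\setminus U$. Put $w=\sum|f_i|^2-C$, with $C$ so large that $w\le-3$ on $\bar M$. For large $K_0$, define $r=\rmax_1(K_0r_0,w)$ in a collar of $\partial M$, and $r=w$ elsewhere. This function is smooth and plurisubharmonic, and it vanishes on $\partial M$. It is strictly plurisubharmonic on $\bar M\setminus U$. Hence $\underline u=u_0+Kr$ satisfies \eqref{sub} for large $K$.
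\end{proof}

\begin{remark}
The criterion also applies to the products $M=X\times S$ with Levi flat boundary studied in \cite{Yu1}. Let $X$ be a closed K\"ahler manifold, and let $S$ be a compact Riemann surface with smooth non-empty boundary. Take a product metric, let $\chi$ be pulled back from $X$, and let $k\ge2$. Given $\psi>0$, problem \eqref{dir} is solvable for some $\varphi$ if and only if \eqref{numk} holds for the subvarieties of $X$.

Necessity follows by restriction to a slice. For sufficiency, Theorem \ref{thm-crit}(a) gives a $(k-1)$-positive form $\chi_{u_0}$ on $X$. Let $\Delta h=1$ in $S$ and $h=0$ on $\partial S$. Then $u_0+Kh$ satisfies \eqref{sub} with $\varphi=u_0$ when $K$ is large.
\end{remark}

\appendix

\section{Polynomials satisfying the structure conditions}\label{app}

\begin{lemma}\label{ex1}
Let $p=a_kt^k-\sum_{j<k}c_jt^j$, with $a_k>0$ and all $c_j\ge0$. Then \eqref{S} holds and $\D=\Gamma_k\cap\{P>0\}$. If some $c_j>0$, then \eqref{N} holds and $\partial\D=\Gamma_k\cap\{P=0\}$.
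\end{lemma}

\begin{proof}
On $\Gamma_k$, the functions $(S_k/S_j)^{1/(k-j)}$, $0\le j<k$, are positive and concave and have positive first derivatives; see \cite{CNS,Tr}. Hence $G=\sum c_jS_j/S_k$ is convex. So the set $\Gamma_k\cap\{G<a_k\}$ is convex, and
$$\log P=\log S_k+\log(a_k-G)$$
is concave on it. Since $P\le0$ on $\partial\Gamma_k$, this set is the component $\D$.

Suppose that $c_j>0$. By Maclaurin's inequality, $a_kS_k\ge c_jS_j\ge c_jS_k^{j/k}$ in $\D$. So $S_k$ is bounded away from zero in $\D$, and $\overline\D\subset\Gamma_k$. On $\Gamma_k\cap\{P=0\}$ we have $\partial_iP=-S_k\,\partial_iG>0$. The remaining assertions follow.
\end{proof}

\begin{lemma}
If all roots of $p$ are real, then \eqref{S} holds.
\end{lemma}

\begin{proof}
By the Grace--Walsh--Szeg\H{o} theorem, $P(\lambda)\ne0$ when all $\lambda_i$ lie in the open upper half-plane. So $s^kP(\lambda/s)$ is hyperbolic in the direction $(\one,0)$. By G{\aa}rding's theorem \cite{Ga}, its hyperbolicity cone is convex and its $k$-th root is concave there. The slice $s=1$ of this cone is $\D$.
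\end{proof}

For example, let $n\ge2$ and $0<\Theta\le\pi$, and take
$$p=\sin\Theta\,\operatorname{Re}(t+\sqrt{-1})^n-\cos\Theta\,\operatorname{Im}(t+\sqrt{-1})^n .$$
Its roots are real, and
$$P=\sin\Big(\Theta-\sum_i\operatorname{arccot}\lambda_i\Big)\prod_i\sqrt{1+\lambda_i^2}.$$
Thus $\D=\{\sum\operatorname{arccot}\lambda_i<\Theta\}$ and \eqref{N} holds. This is the deformed Hermitian Yang--Mills equation. The supercritical phases $\Theta<\pi$ have degree $n$ and were treated in \cite{Ch,CLT}. The critical phase $\Theta=\pi$ has degree $n-1$.

\end{document}
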